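# A $2^{O(\log^* n)}$-approximation for the Santa Claus problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic quasi-polynomial-time $2^{O(\log^* n)}$-approximation for max-min allocation, also called the Santa Claus problem. It applies to arbitrary monotone submodular valuations. The best previous ratio was polylogarithmic, and for additive valuations it dates from 2009. The proof combines a recursive auction with a compression step that reduces congestion from $c$ to $\operatorname{polylog} c$ at a constant loss in value. We derive consequences for ordinary and robust makespan minimization on unrelated machines.

## 1. Introduction

Alghouass, Balkanski, Goyal and Megow [1] study robust scheduling with predictions. Their efficient algorithms use two black boxes for unrelated machines: the 2-approximation for makespan [13], and the 3-approximation for budgeted uncertainty derived from it [8]. Whether the factor 2 can be improved is a central open problem in scheduling. Any improvement requires progress on the max-min counterpart: a $(2-1/\alpha)$-approximation for makespan gives an $(\alpha+\varepsilon)$-approximation for the Santa Claus problem [2]. This paper addresses that problem.

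We are given players $P$ and items $R$, with $n=|P|+|R|$. Player $i$ has an integer-valued monotone submodular function $f_i$ with $f_i(\emptyset)=0$, accessed by value queries. We seek disjoint bundles $B_i$ maximizing $\min_i f_i(B_i)$.

### Previous results

- For additive valuations, Chakrabarty, Chuzhoy and Khanna [9] obtain ratio $n^\varepsilon$ in polynomial time, and a polylogarithmic ratio in time $n^{O(\log n/\log\log n)}$. The best known hardness is 2 [7].
- Bamas, Morell and Rohwedder [3] extend both algorithmic guarantees to submodular valuations.
- Bamas and Rohwedder [4] obtain ratio $\operatorname{poly}(\log\log n)$ in quasi-polynomial time for max-min degree arborescence, a special case. They leave a sublogarithmic ratio for the general problem open, and identify its shared flow networks as the obstacle.

### New results

Logarithms are binary. Running times omit a factor polynomial in the bit length of the values.

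**Theorem 1.** For every integer $k$ with $2\le k\le n$, the submodular Santa Claus problem has a deterministic $\bigl(4k+2^{O(\log^* n)}\bigr)$-approximation running in time $n^{O(\log n/\log k)}$. In particular, it has a $2^{O(\log^* n)}$-approximation in time $n^{O(\log n)}$.

The ratio $2^{O(\log^* n)}$ is asymptotically smaller than every fixed iterate of the logarithm. Theorem 1 therefore improves [9] and [3], and also improves [4] on its special case.

**Corollary 2.** There is $\delta=2^{-O(\log^* n)}$, where $n$ counts jobs and machines, for which the following ratios are achievable on unrelated machines in time $n^{O(\log n)}$.

1. If each machine has at most two distinct finite processing times, makespan has a $(2-\delta)$-approximation.
2. If each machine has at most two distinct finite interval endpoints, robust makespan has a $(2-\delta)$-approximation under interval uncertainty and a $(3-\delta)$-approximation under budgeted uncertainty.

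The two values may depend on the machine. For two values common to all machines, the previous quasi-polynomial ratio for makespan was $2-1/\operatorname{polylog} n$ [2].

We do not obtain a constant ratio for Santa Claus, and we do not improve the ratio for general makespan instances.

### Method and credit

Section 2 reduces the problem to finding bundles whose items can be freed along alternating paths of constant congestion. Section 3 gives an auction that finds such bundles. Section 4 uses it to reach polylogarithmic congestion. Section 5 runs it twice more to reduce congestion exponentially. That last step is repeated $O(\log^* n)$ times.

Several ingredients come from earlier work. The clustering of heavy items is from [5], alternating paths and depth reduction are from [6, 9], and the final rounding is from [7, 13, 15]. Reducing congestion by thinning over many levels is inspired by [4]. The recursion resembles recursive greedy [10], and the repeated shrinking of a parameter resembles [11]. The new ingredients are the auction, its analysis through a linking rank function, and the compression step. Constants are not optimized.

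## 2. Structures and rounding

Try every power of two as a target and scale it to 1. It suffices to find an allocation of value at least $\tau$ whenever $\mathrm{OPT}\ge1$, which gives ratio $2/\tau$. We fix $\tau\le1/(2k)$ in Section 6.

An item $r$ is *heavy* for $i$ if $f_i(\{r\})>\tau$, and *light* otherwise. Given a matching $M$ of heavy player–item pairs, define a digraph $G$ on $P\cup R$. It has an arc $r\to i$ for each $ir\in M$, and an arc $i\to r$ for each heavy pair $ir\notin M$. Items not covered by $M$ are *free*. Paths may consist of a single vertex.

Let $\kappa(S,T)$ be the maximum number of vertex-disjoint paths from $S$ to $T$ in $G$. It is computable by maximum flow. We use the classical fact that, with either argument fixed, $\kappa$ is a matroid rank function of the other [14]. We allow $S$ to be a multiset, with repeated vertices acting as parallel elements. Throughout, "disjoint paths" means vertex-disjoint paths.

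**Definition.** A *structure* is a finite set of nodes with the following data.

- Each node $z$ has a player $i(z)$ and a set $B_z$ of items light for that player.
- Each $r\in B_z$ has a value $u_z(r)\in 2^{\mathbb Z}$. We require $f_{i(z)}(B)\ge u_z(B):=\sum_{r\in B}u_z(r)$ for all $B\subseteq B_z$.
- Each pair $(z,r)$ with $r\in B_z$ is a *link*. It has a path in $G$ from $r$, ending either at a free item or at the player of a designated node, its *head*.

The structure has *quality* $q$ if $u_z(B_z)\ge q$ for every node. It has *congestion* $c$ if each vertex lies on at most $c$ paths. Different nodes may have the same player.

Call a set $A\subseteq P$ *sufficient* if some fractional matching $\bar x$ of heavy pairs covers every player outside $A$ fully, uses no free item, and has value at least $1/2$ on every edge of $M$.

**Lemma 3 (rounding).** Suppose a structure has quality $q$ and congestion $c$, and its players contain a sufficient set. If $q\ge4c\tau$, an allocation of value at least $\tau$ can be found in polynomial time.

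*Proof.* Start from $\bar x$ and put $\beta=1/(2c)$. For every link $(z,r)$, give $z$ a $\beta$ fraction of $r$. Along the link's path, subtract $\beta$ on edges of $M$ and add $\beta$ on the other edges.

All values stay nonnegative. Matched items keep their load, and free items receive load at most $1/2$. Every player without a node remains fully covered by heavy items.

For each other player, discard its heavy items and keep one node. That node has fractional $u$-value at least $\beta q\ge2\tau$. Sort its fractional items by decreasing value and cut them into consecutive slots of mass one, the last possibly partial.

By integrality of bipartite matching, we can assign distinct items to all full slots and all players without nodes. The item assigned to a slot is worth at least the fractional value of the next slot. So each node loses at most the value of its first slot, which is at most $\tau$. ∎

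For $X\subseteq P$, let $N(X)$ be the set of items heavy for some player in $X$.

**Lemma 4 (groups).** Suppose $y\in\mathbb Q^P$ satisfies
$$y\ge0,\qquad y(X)\ge|X|-|N(X)|\quad\text{for all }X\subseteq P.\tag{1}$$
In polynomial time we can find a matching $M$ and disjoint groups of players such that each group $Z$ has $y(Z)\ge1/8$, and every set meeting all groups is sufficient.

*Proof.* By Hall's theorem, some fractional matching $x$ of heavy pairs covers each player $i$ to extent at least $1-y_i$. Cancel cycles to make its support a forest. Root each tree containing an item at an item. At each item, delete all child edges except one of largest value.

Every deleted edge has value at most $1/2$. Items now have degree at most two, and in each component at most one player has lost an edge. Consider a component containing players.

If it contains an item of degree one, re-root it there and match every player to its parent. No group is needed, and we use $\bar x=M$ on this component.

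Otherwise it has $s$ players and $s-1$ items. Its total $y$-weight $Y$ satisfies $s-Y\le s-1+1/2$, so $Y\ge1/2$. View it as a tree on players whose edges are items. For a player $v$, let $M_v$ match every other player to the first item on its path to $v$. Choose a player $o$ whose removal leaves branches of weight at most $Y/2$, and use $M=M_o$.

If $y_o\ge1/8$, create the group $\{o\}$ and use $\bar x=M$. Otherwise the branches have total weight at least $3Y/4$. Take branches in decreasing order of weight until their total reaches $Y/4$. This total is at most $Y/2$. The chosen branches and the remaining branches thus form two groups, each of weight at least $1/8$.

Given players $v,v'$ from these two groups, use $\bar x=(M_v+M_{v'})/2$. The matchings $M_v$ and $M_{v'}$ differ from $M$ on disjoint sets of items, so $\bar x$ has the required properties. ∎

## 3. The auction

All weights and budgets are powers of two. Write $p\equiv_L p'$ when $\log p\equiv\log p'\pmod L$.

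### 3.1 Input

The auction takes four inputs.

**Agents.** An agent $z$ has a player $i(z)$, a set $R_z$ of items light for that player, and a normalized monotone submodular function $g_z\le f_{i(z)}$ on $R_z$.

**Labels.** The labels form a rooted tree with levels $0,\dots,H-1$. For a given $J<H$, each of the levels $0,\dots,J$ has exactly one label. Labels on levels $j<J$ are *rigid*, and the others are *flexible*. If $J>0$, the agents are the nodes of a given structure, with $R_z=B_z$ and $g_z=u_z$.

Each label $a$ and weight $p$ have a set of *exits* $E(a,p)\subseteq P\cup R$ containing all free items. At rigid labels, only free items are exits. A flexible label $a$ on level $j$ has an integer *modulus* $L_a\ge5(j+1)$, and $E(a,p)$ depends only on $\log p\bmod L_a$.

**A threshold** $\theta\ge\tau$.

**Requests.** A request is a set of agents with an initial budget of at least 1. Budgets grow by a given power of two $K\ge2$.

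### 3.2 The algorithm

The state consists of *live nodes* and *active links*, each with a label and a weight. It is initially empty.

For a flexible label $a$, write $p'\succeq p$ if $p'\ge p$ and $p'\equiv_{L_a}p$. Define:

- $S_{a,p}$, the multiset of items of active links with label $a$ and weight $\succeq p$;
- $T_{a,p}$, the set $E(a,p)$ together with the players of live nodes whose label is a child of $a$ and whose weight is $\succeq p$.

**Procedure $\mathrm{Open}(z,a,w)$.** Create a node with agent $z$, player $i(z)$, label $a$, weight $w$ and bundle $B=\emptyset$. Scan the items $r\in R_z$ once, skipping those with zero marginal value. Let $u$ be $g_z(B+r)-g_z(B)$ rounded down to a power of two, and put $p=wu$.

1. Suppose $a$ is rigid. Accept $r$ if the given path of $(z,r)$ ends at a free item. Otherwise call $\mathrm{Open}(z',b,p)$, where $z'$ is the head of $(z,r)$ and $b$ is the child of $a$. Accept $r$ if that call succeeds.
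2. Suppose $a$ is flexible, and put $S=S_{a,p}$, $T=T_{a,p}$. Accept $r$ if $\kappa(S+r,T)>\kappa(S,T)$. Otherwise go through all children $b$ of $a$ and all agents $z'$ satisfying
$$\kappa(S+r,T+i(z'))>\kappa(S,T),$$
calling $\mathrm{Open}(z',b,p)$. Stop and accept $r$ at the first success.

An accepted item joins $B$ and becomes an active link with label $a$, value $u$ and weight $p$. An item that is tried but not accepted is *blocked at weight $p$*.

As soon as the accepted values total at least $2\theta$, the node becomes live and the call succeeds. If the scan ends first, the call fails and **undoes every change made during it**.

By submodularity, any subset of $B$ has $g_z$-value at least the sum of its link values. Since $u\le\tau\le\theta$, a call of weight $w$ accepts links of total weight at most $3\theta w$. Each successful subcall corresponds to an accepted link of the same weight. Hence a call on level $i$, together with the calls reached from it through successful subcalls, accepts total weight at most
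$$(3\theta)^{j-i+1}w\tag{2}$$
on level $j$.

**Rounds.** While some request has no live node on level 0, choose one. Call $\mathrm{Open}$ on its agents in turn, with the root label and its current budget, until a call succeeds. If all calls fail, multiply its budget by $K$.

After a success, clean up the levels in the order $H-1,\dots,0$:

1. At a rigid label, drop each active link whose opened node has died.
2. At a flexible label $a$, process weights $p$ in decreasing order. Drop as few links of weight exactly $p$ as possible to obtain
$$\kappa(S_{a,p},T_{a,p})=|S_{a,p}|.\tag{3}$$
3. Every live node on this level whose active links have total value below $\theta$ dies.

Step 2 is possible because the heavier links in $S_{a,p}$ are already independent in the matroid $\kappa(\cdot,T_{a,p})$, and so extend to a basis. The number of links dropped equals the *deficiency* $|S_{a,p}|-\kappa(S_{a,p},T_{a,p})$. The remaining links of a dead node stay active. A death does not change any budget.

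### 3.3 Output

Suppose the auction ends. For each flexible label and each residue of the logarithmic weight, (3) supplies disjoint paths for all active links in that class. If a path does not end at an exit, choose as its head a live node responsible for its endpoint. Rigid links keep their given paths, and their heads are the nodes they opened.

Each node is the head of at most one link. Keep only the nodes reachable from live nodes on level 0, with their active links. We obtain a forest with these properties.

- **(O1)** Each request has one root. Its agent belongs to the request, and its weight is the final budget. Every node has links of total value at least $\theta$.
- **(O2)** A link with label $a$ and weight $p$ either ends in $E(a,p)$ or has a head with a child label. The head's weight equals $p$ if $a$ is rigid, and is $\equiv_{L_a}p$ otherwise.
- **(O3)** Links with the same flexible label $a$ and $\equiv_{L_a}$-congruent weights have disjoint paths.

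### 3.4 Deaths

At the end of a round, let $U$ be the sum of current budgets. Let $W$ be the total weight of all successful calls on level 0 so far.

**Lemma 5.** We have $W\le2U$, and at most $3U$ rounds have occurred.

*Proof.* Let $D_j$ be the total weight of nodes that have died on level $j$, with $D_H=0$.

Fix a flexible label $a$ and a weight $p$. Accepting a link of weight exactly $p$ does not increase the deficiency, and neither does dropping a link. Accepting a heavier link in the same class increases it by at most one. The death of a node contributing to $T_{a,p}$ also increases it by at most one.

Summing geometric series, an accepted link of weight $p'$ causes drops of total weight at most $2^{1-L_a}p'$. The death of a node of weight $w$ causes drops of total weight at most $2w$. The latter bound also holds at rigid labels.

A node of weight $w$ dies only after losing link weight at least $\theta w$. By (2),
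$$\theta D_j\le2D_{j+1}+2\cdot32^{-(j+1)}(3\theta)^{j+1}W.$$
Unrolling gives
$$D_0\le W\sum_{j\ge0}(6/32)^{j+1}\le W/2.$$
Live nodes on level 0 have total weight at most $U$. Thus $W\le U+D_0$, and $W\le2U$. Each round increases $U$ or $W$ by at least one. ∎

### 3.5 Failures

We compare the auction with a reference solution. Certain agents $z$ have a *reference bundle* $B_z^*\subseteq R_z$ with $g_z(B_z^*)\ge q$. Each $r\in B_z^*$ has a *reference path* from $r$ to a free item or to the player of an agent, its reference head. When $J>0$, the reference solution is the given structure. When $J=0$, the algorithm need not know it.

A *witness* consists of:

- a rooted tree $\Omega$ with at most 32 children per vertex;
- a map $a(\cdot)$ from $\Omega$ to labels, preserving the root and the parent–child relation;
- for each $\omega\in\Omega$, a set of pairs $(z,w)$ called its *members*, where $z$ has a reference bundle and $w$ is a weight.

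A triple $(z,r,p)$ *arises at* $\omega$ if $r\in B_z^*$ and $p=wu$, where $(z,w)$ is a member of $\omega$ and $u$ is a value that $\mathrm{Open}$ can assign to $r$ for agent $z$. We require:

- **(W1)** For fixed $\omega$ and $p$, the triples arising at $\omega$ have disjoint reference paths.
- **(W2)** If $(z,r,p)$ arises at $\omega$, its reference path either ends in $E(a(\omega),p)$, or has a head $z'$ such that $(z',p)$ is a member of a child of $\omega$.

From now on, put $\epsilon=2^{-31}$ and $\theta=\epsilon q$.

**Lemma 6.** Fix a witness and the end of a round. For each agent, take the largest weight of a failed level-0 call whose agent–weight pair is a member of the root of $\Omega$, or zero if there is none. The sum of these weights is at most $2^{-20(J+1)}W$.

*Proof.* We select sets $\mathcal C_\omega$ of failed calls, with at most one call per agent in each set. At the root, select the calls in the statement. For a child $\omega'$ of $\omega$, consider the failed calls that

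- were made directly by a call in $\mathcal C_\omega$,
- have label $a(\omega')$, and
- have an agent–weight pair that is a member of $\omega'$.

Select a heaviest such call for each agent. Let $F_\omega$ be the total weight of $\mathcal C_\omega$.

**Step 1: failed calls block much weight.** Suppose a selected call for $(z,w)$ reaches the end of its scan with bundle $B$. Then $g_z(B)<4\theta$, so
$$\sum_{r\in B_z^*\setminus B}\bigl(g_z(B+r)-g_z(B)\bigr)\ge q-4\theta\ge q/2.$$
Each item with a positive term was blocked, and its marginal was at least as large when it was tried. Rounding loses at most half. Thus the calls in $\mathcal C_\omega$ block distinct triples arising at $\omega$, of total weight at least $qF_\omega/4$.

Call such a triple $(z,r,p)$ *explained* if its reference head has a call of weight at least $p$ in $\mathcal C_{\omega'}$, for some child $\omega'$. By (W1), triples of equal weight have different heads. So the explained triples have total weight at most
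$$2\sum_{\omega'\text{ child of }\omega}F_{\omega'}.$$
At a rigid label, (W2) shows that every blocked triple is explained.

**Step 2: an unexplained item is spanned.** Let $a=a(\omega)$ be flexible and fix $p$. Let $X$ be the set of items of the unexplained triples of weight $p$, and let $T^*$ be the set of endpoints of their reference paths. By (W1), these items are distinct and $\kappa(X,T^*)=|X|$.

Consider the moment when one of these triples, with item $r$, is blocked. Put $S=S_{a,p}$ and $T=T_{a,p}$. Then $\kappa(S+r,T)=\kappa(S,T)$.

We claim that adding any one $t\in T^*$ to $T$ leaves $\kappa(S+r,T)$ unchanged. Otherwise $t$ is not an exit. By (W2), the triple ending at $t$ then has a head $z'$ with $(z',p)$ a member of a child $\omega'$. Before blocking $r$, the algorithm called $\mathrm{Open}(z',a(\omega'),p)$, and this call failed. That would explain the triple ending at $t$, a contradiction.

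Since $\kappa$ is a rank function of its second argument,
$$\kappa(S+r,T\cup T^*)=\kappa(S,T)\le\kappa(S,T\cup T^*).$$
Thus $S$ spans $r$ in the matroid $\kappa(\cdot,T\cup T^*)$.

**Step 3: count the unexplained items.** From the run, omit every failed call not selected at $\omega$ or at an ancestor of $\omega$, together with its subcalls. Failed calls leave no trace, so the remaining states are unchanged. All calls selected at $\omega$ or its ancestors remain.

Along this shortened run, track
$$\Phi=\kappa(S_{a,p}\cup X',\;T_{a,p}\cup T^*),$$
where $X'\subseteq X$ consists of the items whose triples have been blocked so far. Initially $\Phi=0$, and finally $\Phi\ge|X|$.

By Step 2, adding an item to $X'$ does not increase $\Phi$. Drops, deaths and undoing only remove elements. The only increases come from accepting a link with label $a$ and weight $\succeq p$. That link and the node it may have opened together increase $\Phi$ by at most two.

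So $|X|$ is at most twice the number of these accepted links. Multiply by $p$ and sum over $p$. The unexplained weight is at most four times the weight accepted at label $a$ in the shortened run.

Suppose $\omega$ is on level $j$, with ancestors $\omega_0,\dots,\omega_j=\omega$. By (2), this accepted weight is at most
$$(3\theta)^{j+1}W+\sum_{i\le j}(3\theta)^{j-i+1}F_{\omega_i}.$$

**Step 4: sum over the witness.** Let $F_j$ be the sum of $F_\omega$ on level $j$, with $F_H=0$. A vertex has at most $32^d$ descendants at distance $d$. Hence
$$\frac q4F_j\le2F_{j+1}+\mathbf 1_{j\ge J}\,12\theta\Bigl((96\theta)^jW+\sum_{i\le j}(96\theta)^{j-i}F_i\Bigr).$$
Put $Y_j=(16/q)^jF_j$ and $\eta=1536\epsilon<2^{-20}$. Then
$$Y_j\le\tfrac12Y_{j+1}+\mathbf 1_{j\ge J}\,48\epsilon\Bigl(\eta^jW+\sum_{i\le j}\eta^{j-i}Y_i\Bigr).$$
For $Y=\sum_jY_j$, summation gives $Y\le Y/2+96\epsilon(\eta^JW+Y)$. Therefore
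$$F_0\le Y\le384\epsilon\,\eta^JW\le\eta^{J+1}W.\qquad∎$$

## 4. The first structure

Compression needs more than a congestion bound. We now define the invariant it preserves.

Let $\ell_j$ be the least power of two that is at least $5(j+1)$. Then $\ell_j<10(j+1)$ and $\ell_{j+1}\in\{\ell_j,2\ell_j\}$. For a power of two $J$, define two kinds of *types*.

- A *prefix type* is a pair $(j,o)$ with $0\le j<J$ and $o\in\mathbb Z_{\ell_j}$. For $j<J-1$, its successors are the types $(j+1,o')$ with $o'\equiv o\pmod{\ell_j}$. For $j=J-1$, its successor is core type 0.
- A *core type* is an element $t\in\mathbb Z_{3J}$. Its successor is $t+1$.

Every type has one or two successors. Also, $\ell_j$ divides $16J$ for $j<J$.

A *$J$-structure* is a structure in which each node has a type and a *phase* $\phi(z)\in\mathbb Z_{16J}$. A link $(z,r)$ has the type of $z$ and the phase $\phi(z)+\log u_z(r)$. We require:

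- **(S1)** The head of a link has the link's phase and a successor type.
- **(S2)** Links of the same type have disjoint paths whenever their phases agree modulo $\ell_j$, for prefix type $(j,o)$, or modulo $16J$, for a core type.
- **(S3)** The players of the nodes with types $(0,o)$ form a sufficient set.

There are at most $10J^2+3J\le16J^2$ types. So there are at most $256J^3$ type–phase pairs, and the congestion is at most $256J^3$.

Put $h=\lfloor\log_k n\rfloor+1$, and let $J_0$ be the least power of two with $J_0\ge h$.

**Lemma 7.** If $\mathrm{OPT}\ge1$, we can find a matching $M$ and a $J_0$-structure of quality $\epsilon/2$ in time $n^{O(h)}$.

*Proof.* Fix an optimal allocation. Let $P^*$ be the set of players receiving no heavy item. Let every other player keep just one heavy item.

**A reference solution exists for every $M$.** Start from each item owned by a player in $P^*$. From a matched item, go to its partner in $M$. From a player outside $P^*$, go to its optimal heavy item. Stop at a free item or a player in $P^*$.

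Under this rule, every vertex has at most one predecessor and the starting items have none. We therefore obtain disjoint paths in $G$.

Draw an arc $i\to i'$ on $P^*$ when a path from an item of $i$ ends at $i'$. All in-degrees are at most one. Let $s(i)$ count the vertices reachable from $i$, including $i$.

At most one arc leaving $i$ lies on a cycle. The heads of its other arcs have disjoint reachable sets, so fewer than $k$ of them have $s(i')>s(i)/k$. Delete the items corresponding to these arcs and to the cycle arc. The remaining reference bundle has value at least $1-k\tau\ge1/2$. Each of its heads satisfies $s(i')\le s(i)/k$.

**The auction.** Given $y$ satisfying (1), obtain $M$ and the groups from Lemma 4. Run the auction with the following input.

- The agents are the players, with their valuations restricted to light items.
- The labels form a path of $h$ flexible levels with moduli $\ell_j$. Only free items are exits.
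- The requests are the groups, with initial budget 1. Take $K=2$ and $q=1/2$.

A path $\omega_0,\dots,\omega_{h-1}$ is a witness. The members of $\omega_j$ are all $(i,w)$ with $i\in P^*$ and $s(i)\le n/k^j$. On the last level all reference paths end at free items, because $n/k^h<1$.

Abort if $U$ reaches $2n$. By Lemma 5, there are $O(n)$ rounds, each taking time $n^{O(h)}$.

**An abort gives a separating inequality.** Let $b_Z$ be the last budget at which all calls for group $Z$ failed, or zero if this never happened. Put $b=\sum_Zb_Z$. At an abort, $2n\le U\le n+2b$, so $b>0$ and $W\le2U\le8b$. Lemma 6 gives
$$\sum_Zb_Z|Z\cap P^*|\le2^{-20}W\le b/32.$$
Every point $y'$ of the box $Q=\mathbf 1_{P^*}+[0,1/(32n)]^P$ thus satisfies $\sum_Zb_Zy'(Z)\le b/16$. The current point has $\sum_Zb_Zy(Z)\ge b/8$.

All points of $Q$ also satisfy (1), which can be separated by maximum flow. Run the ellipsoid method [12], starting from a ball containing $[0,2]^P$. At each center, either we separate it from $Q$ or the auction finishes. Since $Q$ has volume at least $(32n)^{-n}$, the auction finishes within polynomially many iterations.

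**Types and phases.** The output forest has quality $\epsilon/2$. Give its roots phase zero and propagate phases down the links as in (S1). Give a node $z$ on level $j$ with weight $w$ the type
$$\bigl(j,\ \log w-\phi(z)\bmod\ell_j\bigr).$$
Properties (O2) and (O3) give (S1) and (S2). The players of the roots meet all groups, which gives (S3). ∎

The matching $M$ is fixed from now on.

## 5. Compression

**Lemma 8.** Let $\mathcal S$ be a $\bar J$-structure of quality $q$, where $64\le\bar J\le J_0$ and $\tau\le\epsilon^2q$. Let $J$ be the least power of two with $2^J\ge256\bar J^3$. Then a $J$-structure of quality $\epsilon^2q$ can be found in time $n^{O(J)}$.

Put $\bar L=16\bar J$ and $L=16J$. We have $J\le\bar J/2$, $L\mid\bar L$ and $\bar L\le2^J$.

The proof uses two auctions. The first merges all the old types into one label, then separates them again a few bits per level. The second starts at the merged label and follows the result until it returns there. The gradual separation gives the second auction a witness of bounded degree.

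### 5.1 The first auction

For a node $z$ of $\mathcal S$ and a weight $w$, define the *color* of $(z,w)$ as
$$\bigl(\operatorname{type}(z),\ \log w-\phi(z)\bmod\bar L\bigr).$$
Call its second component the *offset*. There are at most $2^J$ colors.

If a pair has offset $o$, its links tried at weight $p$ have phase $\log p-o$. By (S2), links tried at a fixed weight by pairs of a fixed color have disjoint paths. By (S1), each resulting pair $(\text{head},p)$ has the same offset and a successor type.

A *trail of length $j$* is a sequence of $j+1$ colors with a common offset divisible by $L$, in which each type is a successor of the preceding one. Encode it by $J+j$ bits: $J$ for the first color and one for each step.

Run the auction with the nodes of $\mathcal S$ as agents, using $3J$ levels, of which the first $J$ are rigid.

- Each node $z$ is a singleton request with initial budget $2^{\phi(z)\bmod L}$. Take $K=2^L$.
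- Levels $0,\dots,2J-1$ have one label each. The flexible ones have modulus $L$.
- For $t=1,\dots,J$, the labels on level $2J-1+t$ are the first $4t-1$ bits of the codes of trails of that length. Parents are given by prefixes, and the modulus is $\min(\bar L,2^tL)$.

The prefixes exist because $4t-1\le3J-1+t$. Every label has at most 16 children.

A last-level label $a$ has modulus $\bar L$ and encodes an entire trail. Let $(\sigma,o)$ be that trail's last color. Include in $E(a,p)$ the player of every node $z'$ for which $(z',p)$ has offset $o$ and a successor type of $\sigma$. At all other labels, only free items are exits.

For each initial color with offset divisible by $L$, the trails starting there with length below $3J$ form a witness. A trail's members are all pairs having its last color. The observations above give (W1) and (W2), with the exits supplying (W2) on the last level.

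Every level-0 call is a root member of one of these at most $2^J$ witnesses. Each current budget is either its initial value or $K$ times a failed budget. Let $U_0$ be the initial sum of budgets. Lemmas 5 and 6 give
$$U\le U_0+2^{16J}\cdot2^J\cdot2^{-20(J+1)}\cdot2U\le U_0+U/2.\tag{4}$$
Hence the auction ends within $6U_0$ rounds.

Its output has a root $\hat z$ for every node $z$ of $\mathcal S$. When a last-level link ends at an exit contributed by $z'$, make $\hat z'$ its head. This gives a structure $\mathcal S'$ of quality $\epsilon q$. Its nodes $x$ keep their levels, labels and weights $w_x$.

We record three properties.

- **(A1)** Every link of weight $p$ with head $x$ satisfies $p\equiv_Lw_x$.
- **(A2)** A node $x$ on a level at most $J$, with agent $z$, satisfies $\log w_x\equiv\phi(z)\pmod L$.
- **(A3)** For a node on a level $j<J$, let its *history* be the sequence of types of the agents from its root to itself. Distinct nodes with the same history have distinct agents.

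Property (A2) holds at the roots and is preserved along rigid links. Property (A1) follows from (O2) and, on the last level, from the offsets being divisible by $L$.

We prove (A3) by induction. It holds at the roots. Suppose two nodes on a later level have the same history and agent. The links of $\mathcal S$ that opened them have the same type, phase and endpoint, so they coincide by (S2). The parents therefore have the same agent, and coincide by induction. So the two nodes were opened by the same link and are equal.

### 5.2 A witness for the second auction

For a node $x$ of $\mathcal S'$, call $(x,w)$ *aligned* if $w\equiv_Lw_x$. By (A1), following a link from an aligned pair gives an aligned pair. Assign *new colors* to aligned pairs as follows.

- If $x$ is on a level $j<J$ and has agent $z$, use $\bigl(\text{history of }x,\ \log w-\phi(z)\bmod\bar L\bigr)$.
- If $x$ has a flexible label $a$, use $\bigl(a,\ \log w-\log w_x\bmod L_a\bigr)$.

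Again call the second component the offset. All aligned pairs on level $J$ have the same new color.

Links tried at a fixed weight by pairs of a fixed new color have disjoint paths. On levels $j<J$, (A3) shows that they are copies of distinct links of $\mathcal S$ with the same type and phase. On the other levels, they have the same label and congruent weights in $\mathcal S'$, so (O3) applies.

Each new color is followed by at most 32 new colors:

- On levels $j<J-1$, the offset is unchanged and the history has at most two extensions.
- From level $J-1$, there is one possible next color.
- On levels $J,\dots,3J-2$, there are at most 16 next labels. The offset is preserved modulo $L_a$, and the modulus at most doubles.
- On level $3J-1$, suppose the label's trail ends in $(\sigma,o)$ and the pair has offset $o'$. The next history is a single successor of $\sigma$. The next offset is $o+o'$ modulo $\bar L$, by the definition of the exits.

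### 5.3 The second auction

Use the nodes of $\mathcal S'$ as agents, with reference quality $\epsilon q$.

- Each node $x$ on level $J$ is a singleton request with initial budget $2^{(\log w_x)\bmod L}$. Take $K=2^L$.
- The labels form a path of $3J$ levels. The first $J$ are rigid, and the rest have modulus $L$.
- On the last level, the exits for weight $p$ include the players of the level-$J$ nodes $x$ of $\mathcal S'$ with $w_x\equiv_Lp$. Elsewhere only free items are exits.

Unfold the successor relation on new colors for $3J-1$ steps, starting from the unique new color on level $J$. The members of a vertex are the aligned pairs of its color. By Section 5.2, this is a witness. In particular, its last level corresponds to level $J-1$ of $\mathcal S'$, whose reference paths end at exits.

Every level-0 call is a root member. So (4) applies again, and the auction ends. If a last-level link ends at an exit contributed by $x$, make the new root for request $x$ its head.

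### 5.4 Assembling the $J$-structure

**The core** consists of the nodes output by the second auction. Give a node on level $t$ with weight $w$ the core type $t$ and the phase $\log w\bmod L$.

Property (S1) follows from (O2) and the choice of exits. For $t\ge J$, (S2) follows from (O3). For $t<J$, the nodes are aligned copies of distinct nodes on level $J+t$ of the first output forest. That level has one label and modulus $L$, so (O3) for the first auction gives (S2).

**The prefix** consists of the nodes of $\mathcal S'$ on levels $j<J$, in the trees whose root agents have types $(0,o)$. Each keeps the type of its agent, and takes its agent's phase modulo $L$. Redirect every link from level $J-1$ with head $x$ to the core root for request $x$. The player is unchanged, and the phase is correct by (A2). Thus (S1) holds.

A prefix type determines its history. By (A3), prefix nodes of the same type have distinct agents. Since $\ell_j\mid L$ for $j<J$, property (S2) is inherited from $\mathcal S$. The players of types $(0,o)$ are unchanged, which gives (S3). The resulting structure has quality $\epsilon^2q$.

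**Running time.** The congestion bound gives $|\mathcal S|\le2^Jn$. By (A3) and (O3), $|\mathcal S'|\le2^{O(J)}n$. Moreover, $2^J$ is polynomial in $\bar J$, and hence in $n$. Both auctions therefore have polynomially many agents and rounds. Their recursion depth is $3J$, so they take time $n^{O(J)}$. This proves Lemma 8. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Apply Lemma 7, and then apply Lemma 8 until the parameter is at most 32. Each step replaces $\bar J$ by at most $\min\{\bar J/2,\ 16+6\log\bar J\}$. The number of steps is therefore $s=O(\log^* n)$, and it depends only on $n$ and $k$.

The final structure has quality $q_*=\epsilon^{2s+1}/2$ and congestion at most $256\cdot32^3=2^{23}$. Choose in advance
$$\tau=\min\{1/(2k),\ 2^{-25}q_*\}.$$
Every auction then has threshold at least $\tau$, and Lemma 3 gives an allocation of value at least $\tau$.

Run this procedure for every target, abandoning a target if the ellipsoid iteration bound is exceeded. Return the best allocation found. The ratio is at most $2/\tau\le4k+2^{O(\log^* n)}$, and the running time is $n^{O(h)}=n^{O(\log n/\log k)}$. ∎

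*Proof of Corollary 2.* We adapt the two-value reduction of [2]. Guess the makespan and scale it to 1. First assign any job that has processing time zero on some machine.

For each processing time $p\in(0,1]$ occurring on a machine, create $\min\{n,\lfloor1/p\rfloor\}$ slots of size $p$ there. Each machine has total slot size at most 2.

Form an additive Santa Claus instance whose items are the slots. Each job is a player. It values a slot at $1/2$ if the slot's size equals its processing time on that machine, and at zero otherwise. Each machine with total slot size above $3/2$ is also a player, and values only its own slots, at their sizes.

A schedule of makespan at most 1 gives every player value at least $1/2$: jobs take their slots and machines take the unused ones. Conversely, an $\alpha$-approximate allocation gives every job a suitable slot. It also leaves total size at least $1/(2\alpha)$ unused by jobs on each machine that is a player. The resulting makespan is at most $2-1/(2\alpha)$. Theorem 1 and binary search prove part 1.

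Under interval uncertainty, the worst scenario consists of the upper endpoints, so part 1 applies directly.

For budget $\Gamma$ and target $T$, use the reduction of [8, Theorem 1]. It assigns a job its upper endpoint on a machine if its deviation there exceeds $T/\Gamma$, and its lower endpoint otherwise. If the robust optimum is at most $T$, this ordinary instance has optimum at most $T$. The robust makespan of any schedule exceeds its makespan in this instance by at most $T$. Each machine still has at most two finite processing times, so part 1 gives ratio $3-\delta$. ∎
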